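\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{note}{Note}
\newtheorem{Def-Not}{Definition--Notation}

\def\CC{\mathbb{C}}
\def\Aa{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}}
\def\GL{\operatorname{GL}}
\def\PGL{\operatorname{PGL}}
\def\gl{\operatorname{gl}}
\def\sll{\operatorname{sl}}
\def\Gr{\operatorname{Gr}}
\def\Br{\operatorname{Br}}
\def\ind{\operatorname{ind}}

\begin{document}

\title[Rational symplectic coordinates for arbitrary Jordan forms]
{Rational symplectic coordinates\\ on the space of Fuchs equations\\ with arbitrary Jordan forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the symplectic space $M$ of irreducible $m\times m$ Fuchs equations whose residues lie in arbitrary fixed conjugacy classes. Let $h$ be the greatest common divisor of the multiplicities of the Jordan blocks, and let $X_h$ be the space of pairs of $h\times h$ matrices up to conjugation. If $\dim M>2$, then $M$ is symplectically birational to the cotangent bundle of the product of $X_h$ and an affine space.

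We prove that $X_h$ is rational for $h=6,10,12,15,30$; its rationality was known for $h\le5$. Rational Darboux coordinates on $M$ follow for all $h$ dividing $60$, apart from two pairs $(h,\dim M)$, and in particular for all $m\le13$. For any $h$, they exist in all large dimensions if and only if $X_h$ is stably rational.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Consider the Fuchs equations\footnote{The ground field is $\CC$ unless another one is named.}
$$
\frac{d}{dz}\Psi=\sum_{n=1}^N\frac{A^{(n)}}{z-z_n}\Psi,\qquad A^{(n)}\in\gl(m),\qquad \sum_{n=1}^NA^{(n)}=0 .
$$
If the poles and the conjugacy classes of the residues are fixed, the irreducible equations, taken up to conjugation, form a symplectic manifold $M$. It is the phase space of isomonodromic deformations, and one would like to have Darboux coordinates that identify it birationally with an affine space.

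A single coadjoint orbit of $\GL(m)$ always has such coordinates \cite{BD,B16}. Babich \cite{B08} gave an explicit symplectic birational isomorphism between $M$ and a product of orbits, under the restriction that all eigenspaces of all residues are one-dimensional. His later construction \cite{B18} applies when the residues have sufficiently many invariant subspaces. For Darboux coordinates built from apparent singularities see \cite{DM}.

Here we put no restriction on the conjugacy classes. The answer is governed by the greatest common divisor $h$ of the multiplicities of the Jordan blocks; in the setting of \cite{B08} it equals $1$. Theorem~\ref{cot} reduces $M$ to the cotangent bundle of
$$X_h=(\gl(h)\oplus\gl(h))/\PGL(h).$$
Its proof combines the work of Crawley-Boevey, Kac and Schofield on quivers.

Whether $X_h$ is rational is a problem of Procesi. The answer is positive for $h\le4$ \cite{Pr,Fo} and, by a recent preprint of Belmans \cite{Be}, for $h=5$. For the other divisors of $420$ only stable rationality was known. It follows from the cases $h=5,7$ \cite{BL} and from the stable birational equivalence of $X_{ab}$ and $X_a\times X_b$ for coprime $a,b$ \cite{Kat,S92}. Theorem~\ref{prod} removes the stabilization from this equivalence when $4\nmid ab$ or $ab=12$, and bounds it in the other cases. So $X_6$, $X_{10}$, $X_{12}$, $X_{15}$ and $X_{30}$ are rational. The consequences for $M$ are collected in the main Theorem~\ref{main}.

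We do not settle whether \emph{every} $M$ has rational Darboux coordinates. By Theorem~\ref{main} this would imply the stable rationality of every $X_h$, which is open already for $h=8$. Also, unlike \cite{B08}, we prove the existence of the coordinates and do not give closed formulas for them.

\section{Spaces $M$ and $X_h$}

Let $\cO_1,\dots,\cO_N\subset\gl(m)$ be conjugacy classes with their Lie--Poisson forms. A set of matrices is \emph{irreducible} if it has no common invariant subspace other than $0$ and $\CC^m$. Put
$$
M:=\Bigl\{(A^{(n)})\in\cO_1\times\dots\times\cO_N \text{ irreducible}:\ \sum_nA^{(n)}=0\Bigr\}\Big/\PGL(m).
$$
This is a smooth symplectic variety by the Marsden--Weinstein theorem. We always assume that it is not empty.

\begin{Def-Not}
For each $n$, each eigenvalue and each size, count the Jordan blocks of $A^{(n)}$ with this eigenvalue and this size. By $h$ we denote the greatest common divisor of all these numbers.
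\end{Def-Not}

\begin{note}\label{small}
The number $h$ divides $m$. If $h=m$, all residues are scalar, and irreducibility gives $m=1$. So $h\le m/2$ for $m>1$.
\end{note}

From now on a quotient $Y/G$ means a variety whose function field is $\CC(Y)^G$. In particular $\dim X_h=h^2+1$. The sign $\approx$ denotes a birational isomorphism, and $\Aa^*$ is an affine space whose dimension is determined by the formula in which it stands.

\emph{Rational Darboux coordinates} on $M$ are a symplectic birational isomorphism between $M$ and $T^*\Aa^d$. A birational isomorphism $Y\approx Y'$ lifts to a symplectic one of the cotangent bundles. So $T^*Y$ has such coordinates whenever $Y$ is rational.

\section{Reflections and the cotangent bundle}

Let $Q$ be a quiver without loops, and let $R(\alpha)$ be the space of its representations of dimension vector $\alpha$. The group $G(\alpha)=\prod_i\GL(\alpha_i)/\CC^*$ acts on $T^*R(\alpha)$ with the momentum map
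$$
\mu_i=\sum_{x\text{ entering }i}xx^*-\sum_{x\text{ leaving }i}x^*x .
$$
Denote by $M(\lambda,\alpha)$ the symplectic variety of isomorphism classes of simple representations of the doubled quiver with $\mu_i=\lambda_i\mathrm I$. It does not depend on the orientation, since an arrow is reversed by $(x,x^*)\mapsto(x^*,-x)$. Let $(\cdot,\cdot)$ be the symmetric Cartan form, $\epsilon_i$ the coordinate vectors, and $p(\alpha)=1-\frac12(\alpha,\alpha)$. We use three known results.

\begin{itemize}
\item[(a)] \cite[Theorem 1.2]{CB1}. The variety $M(\lambda,\alpha)$ is non-empty if and only if $\alpha$ is a positive root, $\lambda\cdot\alpha=0$, and $p(\alpha)>\sum p(\beta_t)$ for every decomposition of $\alpha$ into two or more positive roots $\beta_t$ with $\lambda\cdot\beta_t=0$. In this case $\mu^{-1}(\lambda)$ is irreducible and $\dim M(\lambda,\alpha)=2p(\alpha)$.
\item[(b)] \cite{Kac}. Suppose that $\alpha\ne0$ has connected support and $(\alpha,\epsilon_i)\le0$ for all $i$. Then $\alpha$ is a root. Unless $\alpha$ is divisible and $(\alpha,\alpha)=0$, it is a \emph{Schur root}: a general point of $R(\alpha)$ has trivial stabilizer in $G(\alpha)$.
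\item[(c)] \cite{S01}. If $\alpha$ is a Schur root and $h$ is the greatest common divisor of its components, then $R(\alpha)/G(\alpha)\approx\gl(h)^{p(\alpha/h)}/\PGL(h)$.
\end{itemize}

The next lemma lets us follow the symplectic form through the standard constructions.

\begin{lem}\label{orbit}
Let $G\times G'$ act linearly on a symplectic vector space with momentum maps $\mu,\mu'$. Let $Z$ be an orbit on which $\mu'$ is constant. Then the restriction of the form to $Z$ is the pullback of the Lie--Poisson form of the orbit $\mu(Z)$.
\end{lem}

\begin{proof}
The tangent spaces of $Z$ are spanned by the generating fields. The fields of $G'$ lie in the kernels of both forms, because $\mu'$ is constant on $Z$ and $\mu$ is $G'$-invariant. On the fields of $\xi,\eta\in\operatorname{Lie}G$ both forms equal $\langle\mu,[\xi,\eta]\rangle$. (An overall sign convention is immaterial, since a cotangent bundle has an antisymplectic involution.)
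\end{proof}

\begin{thm}\label{cot}
The variety $M$ is irreducible. If $\dim M\le2$, then $h=1$ and $M$ has rational Darboux coordinates. Otherwise $\dim M=2+2h^2(p-1)$ for an integer $p\ge2$, and $M$ is symplectically birational to
$$T^*\bigl(X_h\times\Aa^{h^2(p-2)}\bigr).$$
All pairs $h\ge1$, $p\ge2$ occur.
\end{thm}

\begin{proof}
\emph{Passage to a quiver.}
Let $\xi_{n,1},\dots,\xi_{n,d_n}$ be the roots of the minimal polynomial of $\cO_n$, with multiplicities. Take the star-shaped quiver with centre $0$ and legs $[n,1],\dots,[n,d_n-1]$, oriented towards the centre. Put
\begin{gather*}
\alpha_0=m,\qquad \alpha_{[n,j]}=\operatorname{rank}\prod_{l\le j}(A^{(n)}-\xi_{n,l}),\\
\lambda_0=-\sum_n\xi_{n,1},\qquad \lambda_{[n,j]}=\xi_{n,j}-\xi_{n,j+1}.
\end{gather*}
The successive differences of the ranks count the Jordan blocks with a given eigenvalue and at least a given size. Hence the greatest common divisor of $\alpha$ is $h$.

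By \cite[\S3]{CB2}, the formula $A^{(n)}=x_{n,1}x_{n,1}^*+\xi_{n,1}$ gives a bijective morphism $M(\lambda,\alpha)\to M$. It is an isomorphism, since both varieties are smooth. It is shown there that in a simple representation all $x$ are injective and all $x^*$ are surjective, and that such data on the $n$-th leg are determined by $A^{(n)}\in\cO_n$ up to the group of the leg. So these data form one orbit of the product of $\GL(m)$ and the group of the leg. By Lemma~\ref{orbit} the isomorphism is symplectic.

\emph{Reflections.}
Let $\lambda_i\ne0$. Orient all arrows at $i$ away from $i$ and collect them into maps $x:\CC^{\alpha_i}\to U$ and $x^*:U\to\CC^{\alpha_i}$. The equation at $i$ is $x^*x=-\lambda_i$. Its solutions form one orbit of $\GL(U)\times\GL(\alpha_i)$. The map $(x,x^*)\mapsto xx^*$ identifies their quotient by $\GL(\alpha_i)$ with the orbit of diagonalizable matrices having the eigenvalues $-\lambda_i$ and $0$, the first with multiplicity $\alpha_i$. Adding $\lambda_i\mathrm I$ turns this orbit into the one attached to the parameter $-\lambda_i$ and the dimension $\dim U-\alpha_i$. This is the reflection of \cite{CBH}, which preserves simplicity and gives
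$$
M(\lambda,\alpha)\cong M(\lambda',\alpha'),\qquad
\alpha'=\alpha-(\alpha,\epsilon_i)\epsilon_i,\quad \lambda'_j=\lambda_j-(\epsilon_i,\epsilon_j)\lambda_i .
$$
By Lemma~\ref{orbit} it is symplectic. It changes neither $h$ nor $p(\alpha)$.

Use these reflections to make $\sum\alpha_i$ minimal. If $\alpha$ is a coordinate vector, then $M$ is a point and $h=1$. Otherwise $(\alpha,\epsilon_i)\le0$ for all $i$. For $\lambda_i\neq0$ this is minimality. For $\lambda_i=0$ simplicity forces $x$ to be injective and $x^*$ to be surjective, so $x^*x=0$ gives $2\alpha_i\le\dim U$. The support of $\alpha$ is connected, again by simplicity.

Put $p=p(\alpha/h)\ge1$, so that $p(\alpha)=1+h^2(p-1)$. If $p=1$, then $h=1$: otherwise the decomposition of $\alpha$ into $h$ copies of the root $\alpha/h$ contradicts (a). By (b), $\alpha$ is a Schur root.

\emph{Removal of $\lambda$.}
Choose an invariant open set $\Omega\subset R(\alpha)$ that is a principal $G(\alpha)$-bundle over its quotient. Since $\lambda\cdot\alpha=0$, we can write $\lambda=\sum c_k\,d\chi_k$, where $c_k\in\CC$ and $\chi_k$ are characters of $G(\alpha)$. Shrink $\Omega$ so that the line bundles on $\Omega/G(\alpha)$ associated with the $\chi_k$ become trivial. Then there are invertible functions $f_k$ on $\Omega$ with $f_k(gx)=\chi_k(g)f_k(x)$.

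The form $\beta=\sum c_k\,df_k/f_k$ is closed and invariant, and $\mu=\lambda$ on its graph. So the fibrewise shift by $\beta$ is an equivariant symplectomorphism of $T^*\Omega$ that takes the level $\mu=0$ to the level $\mu=\lambda$. The quotient of the first level is $T^*(\Omega/G(\alpha))$. The second level is non-empty and open in $\mu^{-1}(\lambda)$, hence dense by (a). Therefore $M$ is symplectically birational to $T^*(R(\alpha)/G(\alpha))$.

Now apply (c). For $p=h=1$ the base is a line. For $p\ge2$ we have $\gl(h)^p/\PGL(h)\approx X_h\times\Aa^{h^2(p-2)}$, by \cite{Pr} or by Lemma~\ref{noname} below.

\emph{Existence.}
Take $m=2h$, $N=p+3$, and diagonalizable classes with two eigenvalues of multiplicity $h$ each. Then $\alpha=h\alpha^0$, where $\alpha^0=(2;1,\dots,1)$ and $p(\alpha^0)=p$. It is a root by (b). Choose the eigenvalues so that the integer vectors orthogonal to $\lambda$ are exactly the multiples of $\alpha^0$. If $h=h_1+\dots+h_k$ with $k\ge2$, then
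$$(p-1)\Bigl(h^2-\sum h_t^2\Bigr)\ge k(k-1)>k-1 .$$
This is the inequality required in (a).
\end{proof}

\section{Twisted forms and the normalizer of the torus}

The next three sections deal with $X_h$. Let a linear algebraic group $G$ act generically freely on an irreducible variety $Y$. Then $Y\to Y/G$ defines a $G$-torsor over the field $\CC(Y/G)$. For a $G$-variety $P$, the generic fibre of $(Y\times P)/G\to Y/G$ is the twist of $P$ by this torsor.

\begin{Def-Not}
A $G$-variety $P$ is \emph{twist-rational} if for every field $K\supset\CC$ its twist by every $G$-torsor over $K$ is rational over $K$.
\end{Def-Not}

Linear representations are twist-rational by Hilbert's Theorem 90, and so are products of twist-rational varieties. Looking at the generic fibre, we get the well-known ``no-name lemma''.

\begin{lem}\label{noname}
Let $G$ act generically freely on $Y$. If $P$ is twist-rational, then $(Y\times P)/G\approx Y/G\times\Aa^{\dim P}$. If $E\to Y$ is an equivariant vector bundle of rank $k$, then $E/G\approx Y/G\times\Aa^k$.
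\end{lem}

For an \'etale $K$-algebra $L$ put $T_L=R_{L/K}\Gm/\Gm$. Recall that
$$H^1(K,T_L)=\ker(\Br K\to\Br L).$$
A $T_L$-torsor is an open subset of a Severi--Brauer variety of degree $\dim_KL$ with the corresponding Brauer class.

Let $T\subset\PGL(h)$ be the diagonal torus and $\Gamma=T\rtimes S_h$ its normalizer. A $\Gamma$-torsor over $K$ gives an \'etale algebra $L$ of degree $h$ and a class $\gamma\in H^1(K,T_L)\subset\Br K$. This is the class of the algebra of degree $h$ defined by the inclusion $\Gamma\subset\PGL(h)$. The endomorphism $(t,\sigma)\mapsto(t^u,\sigma)$ of $\Gamma$ keeps $L$ and multiplies $\gamma$ by $u$.

\begin{Def-Not}
Let $\Gr_k$ be the Grassmannian of $k$-planes in $\CC^h$, where $0<k<h$; the torus $T$ acts on it generically freely. By $\Gr_k^{(u)}$ we denote the same variety with $(t,\sigma)\in\Gamma$ acting as $t^u\sigma$.
\end{Def-Not}

The twist of $\Gr_k^{(u)}$ is a generalized Severi--Brauer variety with the class $u\gamma$. It has a $K$-point if and only if $\ind(u\gamma)$ divides $k$ \cite[Proposition 1.17]{KMRT}. In that case it is rational, as is any projective homogeneous variety with a point.

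\begin{lem}\label{grass}
If $h=kl$ with coprime $k,l$, and $l$ divides $u$, then $\Gr_k^{(u)}$ is twist-rational.
\end{lem}

\begin{proof}
The index of $u\gamma$ divides $h$, and its order divides $k$. The index and the order have the same prime factors, so the index divides $k$.
\end{proof}

\section{Varieties of rows and of ratios}

Let $h\ge6$, and let $V\subset\gl(h)$ be the $\Gamma$-module of matrices $B$ with zero diagonal. Put
$$
P_0:=\prod_i\PP\bigl(B_{ij}:j\ne i\bigr)=(\PP^{h-2})^h,\qquad
P_1:=\prod_{i<j}\PP(B_{ij}:B_{ji})=(\PP^1)^{\binom h2}.
$$
Birationally, $V$ is an equivariant vector bundle over each of them, of rank $h$ and $\binom h2$ respectively. These two reductions correspond to those used in \cite{Le} and \cite{LRRS} to bound the essential dimension of $\PGL(h)$.

The twist of $V$ is a free module of rank two over the \'etale algebra $E$ of unordered pairs of indices. So the twist of $P_1$ is $R_{E/K}\PP^1$, and $P_1$ \emph{is twist-rational}.

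An element $t\in T$ multiplies the ratio $B_{ij}/B_{ji}$ by $(t_i/t_j)^2$. Rescaling the rows by $s_i$ multiplies it by $s_i/s_j$, and so does not change the $T$-orbit in $P_1$. This gives a rational map $P_0\to P_1/T$. The functions
$$\frac{B_{ij}B_{jk}B_{ki}}{B_{ji}B_{kj}B_{ik}}$$
show that $S_h$ acts faithfully on $P_1/T$. Since $T$ acts generically freely on $P_0$, so does $\Gamma$. Diagonalizing the first of the two matrices and using Lemma~\ref{noname}, we get
\begin{equation}\label{start}
X_h\approx(\CC^h\oplus\gl(h))/\Gamma\approx V/\Gamma\times\Aa^{2h}\approx P_0/\Gamma\times\Aa^{3h}.
\end{equation}

By Lemma~\ref{noname}, free variables can be exchanged for twist-rational factors. The idea of paying for a stable equivalence with free variables already contained in $X_h$ is also the basis of \cite{Be}. The $3h$ variables in \eqref{start} are not enough in general. The next proposition shows that one Grassmannian factor releases about $h^2/2$ more.

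\begin{prop}\label{release}
Let $0<k<h$ and $w\equiv1\pmod{2(h-2)}$. Then $\Gamma$ acts generically freely on $P_1\times\Gr_k^{(w)}$, and
$$
(P_0\times\Gr_k^{(w)})/\Gamma\approx(P_1\times\Gr_k^{(w)})/\Gamma\times\Aa^{h(h-3)/2}.
$$
\end{prop}

\begin{proof}
The stabilizer of a general point of $P_1\times\Gr_k^{(w)}$ lies in $T$. Its elements satisfy $t^2=t^w=1$, so it is trivial.

Both quotients map to $(P_1/T\times\Gr_k/T)/S_h$. Let $K$ be the function field of this base, and let $F_0,F_1$ be the generic fibres. By Lemma~\ref{noname}, the function field of $(V\times\Gr_k^{(w)})/\Gamma$ is purely transcendental over both $K(F_0)$ and $K(F_1)$. Hence $F_0$ and $F_1$ are stably birational over $K$. We show that both are birational to Severi--Brauer varieties.

Let $T\times T$ act on $P_1\times\Gr_k$, the first factor multiplying the ratios by $t_i/t_j$ and the second acting in the standard way. This action is generically free, and our torus is embedded in $T\times T$ by $t\mapsto(t^2,t^w)$. Since $w$ is odd, the quotient group is $S_h$-equivariantly isomorphic to $T$. So $F_1$ is birational to a $T_L$-torsor, and hence to a Severi--Brauer variety $\Sigma_1$ of degree $h$.

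For $F_0$, let $D$ be the torus with the coordinates $q_{ij}=q_{ji}$, $i\ne j$. Put $c=(1-w)/(h-2)$. Let $q\in D$ act on $P_0$ by $B_{ij}\mapsto q_{ij}B_{ij}$, and on $\Gr_k$ by the diagonal matrix with the entries $(\prod_{l\ne j}q_{jl})^c$. This action commutes with $T$, is compatible with $S_h$, and preserves the map
\begin{equation}\label{fib}
P_0\times\Gr_k^{(w)}\longrightarrow P_1/T\times\Gr_k/T .
\end{equation}
The torus $D$ is transitive on a general fibre of $P_0\to P_1/T$. Indeed, two matrices of such a fibre have the same ratios after a rescaling of rows.

A pair $(q,t)\in D\times T$ fixes a general point of $P_0$ exactly when $q_{ij}=s_it_j$ for some $s_i$. By symmetry this means $q_{ij}=\kappa t_it_j$ with a scalar $\kappa$. Such a pair acts on $\Gr_k$ as $t^{w+c(h-2)}=t$. Consequently $D\times T$ is transitive on a general fibre of \eqref{fib}, and the stabilizer is the group of scalars $\Gm\subset D$. After division by $T$ and $S_h$ we see that $F_0$ is birational to a torsor under $T_E$. So it is birational to a Severi--Brauer variety $\Sigma_0$ of degree $\nu=\binom h2$.

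Being stably birational, $\Sigma_0$ and $\Sigma_1$ have the same splitting fields. In particular the index $d$ of $\Sigma_0$ is at most $h$. Let $\Sigma$ be the Severi--Brauer variety of the underlying division algebra of $\Sigma_0$. Then $\Sigma_0\approx\Sigma\times\Aa^{\nu-d}$ by \cite{Ro}, and $\nu-d\ge h-1$. Each of $\Sigma,\Sigma_1$ is a projective space over the function field of the other. Hence
$$
\Sigma_0\approx\Sigma\times\Sigma_1\times\Aa^{\nu-d-h+1}\approx\Sigma_1\times\Aa^{\nu-h}. \qedhere
$$
\end{proof}

\section{Configuration space $W$ and the decomposition of $X_h$}

Let $h=ab$ with coprime $a,b\ge2$; then $h\ge6$. We shall compare both $X_h$ and $X_a\times X_b$ with one space of configurations.

\begin{Def-Not}
Put $H=\PGL(a)\times\PGL(b)$, $Y=\PP^{a-1}\times\PP^{b-1}$, and
$$W:=Y^h/(H\times S_h).$$
\end{Def-Not}

The action of $H\times S_h$ on $Y^h$ is generically free. This is clear for $H$. The kernel of the action of $S_h$ on $Y^h/H$ is a normal subgroup, so it is enough to find a $3$-cycle outside it. Let $c=\min(a,b)$, and move the first $c+1$ points of $\PP^{c-1}$ to the standard frame. There remain $h-c-1\ge3$ free points, and a $3$-cycle on them acts non-trivially.

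Dividing the $a\times h$ matrices by $\GL(a)$ and by $\Gm^h$ in the two possible orders gives the Gelfand--MacPherson correspondence $\Gr_a/T\approx(\PP^{a-1})^h/\PGL(a)$, and similarly for $b$. Hence
$$
W\approx(\Gr_a\times\Gr_b)/\tilde\Gamma,\qquad \tilde\Gamma:=(T\times T)\rtimes S_h ,
$$
and the action of $\tilde\Gamma$ is generically free.

\begin{prop}\label{toW}
Let $u+v=1$, $b\mid u$ and $a\mid v$. For every twist-rational $\Gamma$-variety $P$,
$$(P\times\Gr_a^{(u)}\times\Gr_b^{(v)})/\Gamma\approx W\times\Aa^*.$$
\end{prop}

\begin{proof}
Let $(t_1,t_2,\sigma)\in\tilde\Gamma$ act on $P$ as $(t_1t_2,\sigma)\in\Gamma$, and on the variety $T$ by $\tau\mapsto t_1^vt_2^{-u}\sigma(\tau)$. The map $(t_1,t_2)\mapsto(t_1t_2,\,t_1^vt_2^{-u})$ is an automorphism of $T\times T$, and it sends $(t^u,t^v)$ to $(t,1)$. So $\tilde\Gamma$ is transitive on $T$, and the stabilizer of $1$ is $\{(t^u,t^v,\sigma)\}\cong\Gamma$. Therefore
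$$
(P\times\Gr_a^{(u)}\times\Gr_b^{(v)})/\Gamma\approx(P\times T\times\Gr_a\times\Gr_b)/\tilde\Gamma .
$$
The generic fibre of the right-hand side over $W$ is the product of the twists of $P$ and $T$. The first is rational by assumption.

The $\tilde\Gamma$-torsor over $K=\CC(W)$ gives an algebra $L$ and two classes $\gamma_1,\gamma_2\in H^1(K,T_L)$. The torsor maps equivariantly to $\Gr_a$ and to $\Gr_b$, so their twists have $K$-points. Hence $a\gamma_1=b\gamma_2=0$. The twist of $T$ is the $T_L$-torsor of class $v\gamma_1-u\gamma_2=0$. It is therefore $T_L$ itself, which is open in a projective space.
\end{proof}

For the second comparison we need a theorem of Klyachko (see \cite[Theorem 2.1]{FG}): \emph{if $L_a,L_b$ are \'etale algebras of coprime degrees over an infinite field, then the torus $\Theta=T_{L_a\otimes L_b}/(T_{L_a}\times T_{L_b})$ is rational.} The splitting \eqref{split} below is an equivariant form of Florence's decomposition of the Severi--Brauer variety of a tensor product \cite{Fl}.

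\begin{prop}\label{fromW}
$W\times\Aa^{h^2-\dim W}\approx X_a\times X_b\times\Aa^*$.
\end{prop}

\begin{proof}
Put $\mathfrak h=\sll(a)\oplus\sll(b)$ and identify $\CC^h$ with $\CC^a\otimes\CC^b$. We compute the variety
$$Z:=(\mathfrak h\oplus\gl(h))/H,\qquad \dim Z=h^2,$$
in two ways.

As an $H$-module, $\gl(h)=\mathfrak h\oplus\CC\oplus(\sll(a)\otimes\sll(b))$. The action on $\mathfrak h\oplus\mathfrak h$ is generically free, and $(\mathfrak h\oplus\mathfrak h)/H\times\Aa^4\approx X_a\times X_b$. The other two summands have dimension more than $4$. So Lemma~\ref{noname} gives $Z\approx X_a\times X_b\times\Aa^*$.

Now put $K=\CC(\mathfrak h)^H$. The generic $H$-orbit in $\mathfrak h$ has a $K$-point, namely a pair of companion matrices. They generate \'etale algebras $L_a,L_b$ and identify $K^a,K^b$ with $L_a,L_b$. The stabilizer of this point is $J=T_{L_a}\times T_{L_b}$. Thus for any $H$-variety $Z'$ the function field of $(\mathfrak h\times Z')/H$ is $K(Z')^J$.

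The generic fibre of $T_{L_a\otimes L_b}\to\Theta$ is a $J$-torsor. It is given by two Brauer classes, killed by $a$ and by $b$ respectively. Their sum is zero, because the induced $T_{L_a\otimes L_b}$-torsor is trivial. So both vanish. By Klyachko's theorem there is a $J$-equivariant birational isomorphism over $K$
\begin{equation}\label{split}
\PP(L_a\otimes L_b)\approx\PP(L_a)\times\PP(L_b)\times\Aa^{(a-1)(b-1)},
\end{equation}
where $J$ acts trivially on the last factor.

A general matrix is the unordered set of its eigenlines with their eigenvalues. Hence $\gl(h)\approx(\PP^{h-1}\times\Aa^1)^h/S_h$, equivariantly. Substituting \eqref{split} and putting $l=(a-1)(b-1)+1$, we get
$$
Z\approx\bigl(\mathfrak h\times Y^h\times(\Aa^l)^h\bigr)/(H\times S_h)\approx W\times\Aa^*.
$$
The last step is Lemma~\ref{noname}, since $\mathfrak h\oplus(\Aa^l)^h$ is a linear representation of $H\times S_h$.
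\end{proof}

\begin{thm}\label{prod}
Let $h=h_1\cdots h_k$ be the decomposition into powers of distinct primes, and let $e$ be the largest power of $2$ dividing $h$. Put $r=\max\{0,\,e(h-e)-3h\}$. Then
$$X_h\times\Aa^r\approx X_{h_1}\times\dots\times X_{h_k}\times\Aa^*.$$
Here $r=0$ if $4\nmid h$ or $h=12$. In particular $X_6$, $X_{10}$, $X_{12}$, $X_{15}$, $X_{30}$, $X_{20}\times\Aa^4$ and $X_{60}\times\Aa^{44}$ are rational.
\end{thm}

\begin{proof}
We may assume $k\ge2$. Write $h=ab$ with coprime $a,b\ge2$, taking $a=e$ if $h$ is even. Then $b$ is odd. Since $r=0$ for odd numbers, by induction it suffices to prove that $X_h\times\Aa^r\approx X_a\times X_b\times\Aa^*$.

An odd divisor of $h$ is coprime to $2(h-2)$. So we can choose $u$ with
$$u\equiv0\pmod b,\qquad u\equiv1\pmod{2a(h-2)},$$
and put $v=1-u$. For even $h$ put $w=u$. For odd $h$ choose $w$ divisible by $h$ with $w\equiv1\pmod{2(h-2)}$. By Lemma~\ref{grass} the varieties $\Gr_a^{(u)}$, $\Gr_b^{(v)}$ and $\Gr_e^{(w)}$ are twist-rational.

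We have $\dim\Gr_e=e(h-e)\le3h+r$. So \eqref{start}, Lemma~\ref{noname} and Proposition~\ref{release} give
\begin{align*}
X_h\times\Aa^r&\approx(P_0\times\Gr_e^{(w)})/\Gamma\times\Aa^{3h+r-e(h-e)}\\
&\approx(P_1\times\Gr_e^{(w)})/\Gamma\times\Aa^s,
\end{align*}
where $s=\tfrac12h(h-3)+3h+r-e(h-e)$.

If $h$ is even, then $\Gr_e^{(w)}=\Gr_a^{(u)}$ and $s\ge h(h-3)/2\ge h^2/4\ge\dim\Gr_b$. In this case put $P=P_1$. If $h$ is odd, then $s=h(h+1)/2+1>\dim\Gr_a+\dim\Gr_b$. In this case put $P=P_1\times\Gr_1^{(w)}$. In both cases $P$ is twist-rational, and Lemma~\ref{noname} lets us exchange free variables for the missing Grassmannians:
$$
X_h\times\Aa^r\approx(P\times\Gr_a^{(u)}\times\Gr_b^{(v)})/\Gamma\times\Aa^*\approx W\times\Aa^*.
$$
The second step is Proposition~\ref{toW}. The dimension of these varieties is $h^2+1+r>h^2$, so Proposition~\ref{fromW} applies and gives the required isomorphism.

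The last assertion follows from the rationality of $X_2$, $X_3$, $X_4$ \cite{Pr,Fo} and $X_5$ \cite[Theorem A]{Be}.
\end{proof}

\begin{note}
For $h=6$ the chain reads as follows. From $X_6\approx P_0/\Gamma\times\Aa^{18}$ we spend $8$ variables on $\Gr_2$, release $9$, and spend $9$ on $\Gr_3$. This gives $X_6\approx W\times\Aa^{30}$ with $\dim W=7$, and $W\times\Aa^{29}\approx X_2\times X_3\times\Aa^{21}$.
\end{note}

\section{Darboux coordinates on $M$}

We can now state the main theorem. The preprint \cite{Be} is used in it only for the cases of part (2) in which $5$ divides $h$.

\begin{thm}\label{main}
Let $\cO_1,\dots,\cO_N$ be arbitrary conjugacy classes with $M\ne\emptyset$, and let $\dim M=2d$.
\begin{enumerate}
\item If $d\ge2$, then $M$ is symplectically birational to $T^*(X_h\times\Aa^{d-h^2-1})$. In particular its symplectic birational type depends only on $h$ and $d$.
\item If $h$ divides $60$, then $M$ has rational Darboux coordinates, except possibly when $(h,d)$ is $(20,401)$ or $(60,3601)$. In these two cases $M$ is a rational variety, and $M\times T^*\Aa^4$, respectively $M\times T^*\Aa^{44}$, has rational Darboux coordinates.
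\item If $m\le13$, then $M$ has rational Darboux coordinates.
\item For every $h$ the following statements are equivalent:
\begin{itemize}
\item[I.] $X_h$ is stably rational;
\item[II.] some $M$ with this $h$ is stably rational;
\item[III.] all $M$ with this $h$ and sufficiently large $d$ have rational Darboux coordinates.
\end{itemize}
They hold for every $h$ dividing $420$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Theorem~\ref{cot}, which also covers $d\le1$. So let $d=1+h^2(p-1)$ with $p\ge2$.

For a divisor $h$ of $60$ other than $20$ and $60$, the variety $X_h$ is rational, by the known cases $h\le5$ and Theorem~\ref{prod}. For $h=20$ or $60$ and $p\ge3$, the variety $X_h\times\Aa^{h^2(p-2)}$ is rational by Theorem~\ref{prod}, since $h^2>44$. In all these cases $M$ is symplectically birational to the cotangent bundle of a rational variety. The two remaining cases have $p=2$. In them $M$ is symplectically birational to $T^*X_h$, and $T^*X_h\approx X_h\times\Aa^{h^2+1}$ as a variety. So both claims follow from Theorem~\ref{prod}. This proves (2).

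For $m\le13$ we have $h\le6$ by Note~\ref{small}, which gives (3).

In (4), statement II implies I because $M$ is stably birational to $X_h$. If $X_h\times\Aa^k$ is rational, then by (1) Darboux coordinates exist for all $d\ge h^2+1+k$, so I implies III. Statement III implies II because all $p\ge2$ occur. Finally, $X_5$ and $X_7$ are stably rational \cite{BL}, so Theorem~\ref{prod} gives I for all divisors of $420$.
\end{proof}

\end{document}
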